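\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\re}{\operatorname{Re}}

\title{The growth of Fourier coefficients of Siegel cusp forms of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a nonzero Siegel cusp form of degree $n$, weight $k$ and arbitrary level. We prove that the growth exponent of its Fourier coefficients exceeds the value $\frac k2-\frac{n+1}4$ predicted by Resnikoff and Salda\~na by an amount of exact order $n$. The excess is larger than $n/10^4$ as soon as $n\ge10^5$. No hypothesis is made on $F$; in particular $F$ may satisfy the Ramanujan conjecture. The proof finds Ikeda lifts of degree proportional to $n$ inside Fourier--Jacobi coefficients, by means of a Rankin--Selberg integral which unfolds to a non-unique model.
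\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1974, Resnikoff and Salda\~na \cite{RS} proposed an analogue in higher degree of the Ramanujan--Petersson bound for Fourier coefficients. Let $S_k^n$ be the space of holomorphic Siegel cusp forms of degree $n$ and weight $k\in\frac12\Z$ on all congruence subgroups, with the theta multiplier if $k\notin\Z$. Write $F(Z)=\sum_{T>0}a_F(T)e^{2\pi i\tr(TZ)}$. For $F\ne0$, define the \emph{excess} $\beta(F)$ as the infimum of the real numbers $\beta$ such that
\begin{equation}\label{eq-def}
a_{F|\gamma}(T)\ll_{F,\gamma}(\det T)^{\frac k2-\frac{n+1}4+\beta}\qquad\text{for every }\gamma\in\Sp_{2n}(\Q).
\end{equation}
It is enough to take one $\gamma$ for each of the finitely many cusps, and only $\gamma=1$ if $F$ has level one. The Rankin--Selberg method and Hecke's bound give
\[
0\le\beta(F)\le\tfrac{n+1}4,
\]
and the conjecture of \cite{RS} is that $\beta(F)=0$.

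The conjecture is true in mean square \cite{BR}. The exceptions in the literature are special forms: theta series of small weight, Saito--Kurokawa lifts and Ikeda lifts \cite{BR,Koh}. All of these violate the Ramanujan conjecture for Hecke eigenvalues, and the conjecture is now usually stated for forms which are not lifts (see \cite{PS} for degree two). The two ends of the above interval differ by about $n/4$. So the first question in large degree is whether the predicted exponent is right to first order, that is, whether $\beta(F)=o(n)$ for at least some forms. Our first result says that this never happens.

\begin{thm}\label{thm-main}
Let $n\ge10^5$ and $k\in\frac12\Z$. Every nonzero $F\in S_k^n$ satisfies
\[
\beta(F)>\frac n{10^4}.
\]
In particular, if $F$ has level one, then $|a_F(T)|>(\det T)^{\frac k2-\frac{n+1}4+\frac n{10^4}}$ for matrices $T$ of arbitrarily large determinant.
\end{thm}

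Together with Hecke's bound this gives $\beta(F)\asymp n$, uniformly in the form, the weight and the level. Thus every cusp form of large degree has an excess of the same order as an Ikeda lift. We have not tried to optimize the two constants. The large coefficients are produced by repeated scaling at a prime, and the argument says nothing about small degrees or about matrices of fundamental discriminant.

Theorem~\ref{thm-main} is a consequence of the following statement on Fourier--Jacobi coefficients, which is our second result.

\begin{thm}[Theorem~\ref{thm-ikeda}]\label{thm-intro}
Let $n\ge10^4$ be even and let $k\ge\frac n2+2$ be an integer. Let $\pi\subset S_k^n$ be an irreducible $\Sp_{2n}(\A_f)$-module with $\nu(\pi)\le n/20$ which has a nonzero genus average. Then there is an Ikeda lift $\sigma\subset S_k^n$ such that $V_r(\pi)$ and $V_r(\sigma)$ are not orthogonal, for every even $r\ge2$ with $r+1<n/350$. Here:
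\begin{enumerate}
\item $\nu(\pi)$ is the least $\nu$ such that the Satake parameters at all unramified primes $p$ have absolute value at most $p^\nu$;
\item a genus average is the average of a $T$-th Fourier coefficient over the adelic special orthogonal group of $T$;
\item $V_r(\pi)\subset S^r_{k-(n-r)/2}$ is spanned by the theta components of the Fourier--Jacobi coefficients of the forms in $\pi$.
\end{enumerate}
\end{thm}

Precise definitions are in Section~\ref{sec-prelim}.

We now outline the proof. The $T$-th Fourier coefficient of $\pi$ is a non-unique model, whereas that of an Ikeda lift is unique and is invariant under $\SO_T$. As in the New Way integral of Piatetski-Shapiro and Rallis \cite{PSR}, where a theta series plays the role of the Ikeda lift, we pair the two forms against a Siegel Eisenstein series. The resulting Dirichlet series involves only the genus averages of $\pi$. We show that these averages cancel by a power which is linear in $n$ (Theorem~\ref{thm-genus}). Hence the series converges absolutely far to the left of its usual abscissa. If $V_r(\pi)$ and $V_r(\sigma)$ were orthogonal, the second term identity of Gan, Qiu and Takeda \cite{GQT} would force the series to vanish at a point of this region, for a large space of sections. A local argument extends the vanishing to all sections. Absolute convergence then lets us isolate one nonzero term, and this is a contradiction. Finally, we obtain a nonzero genus average after lowering the degree by a constant factor (Proposition~\ref{prop-descent}). That step uses the Rallis inner product formula and the functorial transfer obtained from the generalized doubling method by Cai, Friedberg and Kaplan \cite{CFK}. We do not use Arthur's classification.

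There are several other works on related questions. For upper bounds in general degree see \cite{BR,BK}, and for large fundamental coefficients in degree two see \cite{JLS}. Inner products of Fourier--Jacobi coefficients were related to Eisenstein series by Kohnen and Skoruppa \cite{KS} and by Yamazaki \cite{Yam}. The idea of controlling Hecke operators of a subgroup through equidistribution and matrix coefficients of the ambient group goes back to Burger and Sarnak \cite{BS}.

The paper is organized as follows. Section~\ref{sec-prelim} fixes notation, proves some elementary properties of the excess and recalls what we need about Eisenstein series. In Section~\ref{sec-ikeda} we choose the Ikeda lift. In Section~\ref{sec-statement} we introduce the global integral, state three results and deduce Theorem~\ref{thm-main} from them. They are proved in Sections~\ref{sec-nonorth}, \ref{sec-meansquare} and~\ref{sec-descent}.

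\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}
Let $\A=\R\times\A_f$ be the ad\`eles of $\Q$, and let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. For an algebraic group $J$ put $[J]=J(\Q)\backslash J(\A)$. Write
\[
G=G_n=\Sp_{2n},\qquad K=G(\widehat\Z),\qquad \rho=\tfrac{n+1}2,\qquad T[a]={}^taTa.
\]
The Siegel parabolic subgroup $P$ consists of the products of
\[
m(a)=\left[\begin{smallmatrix}a&0\\0&{}^ta^{-1}\end{smallmatrix}\right]\quad(a\in\GL_n),\qquad u(b)=\left[\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right]\quad(b\in\Sym_n).
\]
Let $Q_j$ be the standard parabolic subgroup with Levi factor $\GL_j\times G_{n-j}$, and let $U_j$ be its unipotent radical. The function $H(u(b)m(a))=|\det a|$ is extended to $G(\A)$ by the Iwasawa decomposition. For a character $\mu$ of $\Q_p^\times$, let $I_n(\mu)$ be the normalized induction of $\mu\circ\det$ from $P(\Q_p)$. The quadratic character attached to $\Q(\sqrt t)$ is $\chi_t$.

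For $k\in\Z$ we view $S_k^n$ as a space of cusp forms on $[G]$. It is an admissible, unitarizable $G(\A_f)$-module under right translation $F\mapsto gF$. By strong approximation, its submodules are the subspaces stable under all $F\mapsto F|\gamma$ with $\gamma\in G(\Q)$. All nonzero vectors of an irreducible submodule $\pi$ have the same excess, which we denote by $\beta(\pi)$. Implied constants may depend on $n$, $k$ and the forms under consideration, but not on the parameters $X$ and $p$ of Sections~\ref{sec-meansquare} and~\ref{sec-descent}.

\subsection{Fourier coefficients and genus averages}
Let $k\in\Z$. For a positive definite $T\in\Sym_n(\Q)$ and $a\in\GL_n(\A_f)$ put
\[
c_F(T,a)=|\det a|^{-\rho}(\det T)^{\frac{\rho-k}2}a_{m(a)F}(T),\qquad D(T,a)=|\det a|^{-2}\det T.
\]
Thus $D(T,a)$ is the determinant of the lattice $L=\Q^n\cap a\widehat\Z^n$ with the form $T$. For $\gamma\in\GL_n(\Q)$, $t\in\GL_n(\A_f)$ and $b\in\Sym_n(\A_f)$ we have
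\begin{equation}\label{eq-rules}
\begin{gathered}
c_F(T[\gamma],a)=\operatorname{sgn}(\det\gamma)^kc_F(T,\gamma a),\\
c_{m(t)F}(T,a)=|\det t|^\rho c_F(T,at),\qquad c_{u(b)F}(T,a)=\psi(\tr(T[a]b))c_F(T,a).
\end{gathered}
\end{equation}
Since $\GL_n(\A_f)=\GL_n(\Q)\GL_n(\widehat\Z)$, we have $c_F\ll_\epsilon D^{\beta(F)+\epsilon}$.

Let $\Omega$ be the set of pairs $(T,a)$ modulo $(T[\gamma],a)\sim(T,\gamma a)$. We give it the quotient of counting measure times Haar measure, and put $\Omega(X)=\{X\le D\le2X\}$. On the support of $c_F$, the matrix $T[a]$ stays in a compact subset of $\Sym_n(\A_f)$. In particular $D$ is a rational number with bounded denominator there.

The \emph{genus average} of $F$ is
\[
c_F^\natural(T,a)=\int_{\SO_T(\Q)\backslash\SO_T(\A_f)}c_F(T,ha)\,dh,
\]
where $dh$ is the invariant probability measure. A submodule $\pi$ \emph{has a nonzero genus average} if $c_F^\natural\ne0$ for some $F\in\pi$.

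\subsection{Theta series and Fourier--Jacobi coefficients}
Here $k\in\frac12\Z$. Let $n=j+r$ with $j,r\ge1$. For a positive definite $S\in\Sym_j(\Q)$ and $F\in S_k^n$ put
\[
R_SF(Z)=\sum_Ta_F(S\oplus T)e^{2\pi i\tr(TZ)}.
\]
This is the component indexed by zero in the theta decomposition \cite{Zie} of the Fourier--Jacobi coefficient of $F$ of index $S$. It lies in $S^r_{k-j/2}$. The other components have the form $R_S(F|m(\gamma))$ with $\gamma\in\GL_n(\Q)$ unipotent. For a $G(\Q)$-stable subspace $\pi\subset S^n_k$, let $V_r(\pi)$ be the span of all $R_SF$ with $F\in\pi$.

\begin{lem}\label{lem-FJ}
Let $\pi$ be spanned by the translates of $F\ne0$. Then $V_r(\pi)$ is nonzero and $G_r(\Q)$-stable, and its nonzero elements have excess at most $\beta(F)$. If $k\in\Z$ and $j$ is even, then
\begin{equation}\label{eq-SL}
a_{m(h)R_SF}(T)=a_{m(1_j\oplus h)F}(S\oplus T)\qquad(h\in\SL_r(\A_f)).
\end{equation}
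\end{lem}

\begin{proof}
The space is nonzero because every $T$ can be diagonalized over $\Q$. It is stable under $G_r(\Z)$ by the theta transformation formula, and under the rational Siegel parabolic subgroup by definition. These groups generate $G_r(\Q)$. The bound for the excess now follows from
\[
\tfrac12\left(k-\tfrac j2\right)-\tfrac{r+1}4=\tfrac k2-\tfrac{n+1}4.
\]
Both sides of \eqref{eq-SL} are locally constant in $h$, and they agree on the dense subgroup $\SL_r(\Q)$.
\end{proof}

Let $\vartheta(Z)=\sum_{x\in\Z^n}e^{2\pi i\,{}^txZx}$, of weight $\frac12$. Forms of weight less than $n/2$ are singular \cite{Fre}, so $S_k^n\ne0$ implies $k\ge n/2$.

\begin{lem}\label{lem-theta}
For $F\ne0$ we have $\beta(F\vartheta)\le\max(\beta(F),\frac14)+\frac14$.
\end{lem}

\begin{proof}
Let $\beta>\max(\beta(F),\frac14)$, so that the exponent in \eqref{eq-def} is positive. A translate of $\vartheta$ is a theta series with bounded coefficients, summed over $N^{-1}\Z^n$ for some $N$. So the $T$-th coefficient of $(F\vartheta)|\gamma$ is
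\[
\ll(\det T)^{\frac k2-\frac{n+1}4+\beta}\,\#\{x\in N^{-1}\Z^n:T-x\,{}^tx>0\}.
\]
To count the vectors we may assume that $T$ is Minkowski reduced. Then $x_i^2<t_{ii}$, and $t_{ii}\gg1$ because $T$ has bounded denominators. The number of vectors is therefore $\ll\prod t_{ii}^{1/2}\ll(\det T)^{1/2}$. Since $F\vartheta$ has weight $k+\frac12$, the lemma follows.
\end{proof}

\subsection{Unramified representations}
The \emph{exponents} of an unramified representation of a classical group over $\Q_p$ are the numbers $\log_p|\alpha|$, where $\alpha$ runs over the eigenvalues of its Satake parameter in the standard representation. For $G_n$ they are $0,\pm\nu_1,\dots,\pm\nu_n$ with $\nu_1\ge\dots\ge\nu_n\ge0$. For an irreducible $\pi\subset S_k^n$ with $k\in\Z$, let $\nu(\pi)$ be the supremum of $\nu_1$ over the primes at which $\pi$ is unramified.

\begin{lem}\label{lem-Up}
If $\pi_p$ is unramified, then $\nu_1+\dots+\nu_n\le2n\beta(\pi)$. Moreover $\nu(\pi)^2\le4n\beta(\pi)$.
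\end{lem}

\begin{proof}
The representation $\pi_p$ embeds in a principal series induced from characters $\xi_i$ with $|\xi_i(p)|=p^{\nu_i}$. Hence $m(p1_n)\in G(\Q_p)$ has an eigenvalue of absolute value $p^{-n\rho+\sum\nu_i}$ on the unnormalized Jacquet module along $P$. By Casselman's canonical lifting \cite[\S4.1]{Cas}, this is also an eigenvalue of the operator $\int_{\Sym_n(\Z_p)}u(b)m(p1_n)\,db$ on $\pi$. Let $F$ be an eigenvector. If $c_F(T,a)\ne0$, then \eqref{eq-rules} gives
\[
|c_F(T,ap^e)|=p^{e\sum\nu_i}|c_F(T,a)|,\qquad D(T,ap^e)=p^{2ne}D(T,a)\qquad(e\ge0),
\]
where $p$ is placed at the prime $p$. This proves the first assertion.

By the classification of unramified unitary representations \cite{MT}, the multiset of exponents of $\pi_p$ is a union of progressions $x+\{-\frac{l-1}2,\dots,\frac{l-1}2\}$ of step one with $|x|<1$. So all positive numbers among $\nu_1,\nu_1-1,\nu_1-2,\dots$ are exponents, and $\sum\nu_i\ge\nu_1^2/2$.
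\end{proof}

We also need a consequence of Macdonald's formula \cite{Mac}. Consider an unramified group over $\Q_p$ of fixed type, with half sum of positive roots $\varrho$, and a fixed dominant cocharacter $\lambda$. The double coset of $\lambda(p)$ has degree $\asymp p^{\langle2\varrho,\lambda\rangle}$ and Satake transform
\begin{equation}\label{eq-Mac}
p^{\langle\varrho,\lambda\rangle}\Big(\mathsf m_\lambda+\sum_{\lambda'<\lambda}O(1)\,\mathsf m_{\lambda'}\Big).
\end{equation}
Here $\mathsf m_\lambda$ is the sum over the Weyl orbit of $\lambda$, and the constants are independent of $p$.

\subsection{Eisenstein series}\label{sec-Eis}
Let $n$ be even. For a locally constant function $f$ on $P(\widehat\Z)\backslash K$, let $E(g,s,f)$ be the Siegel Eisenstein series of the standard section which is spherical at infinity and restricts to $f$ on $K$. For $f=1$ it is
\[
E(g,s)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}H(\gamma g)^{s+\rho}.
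\]
An \emph{Eisenstein series of type $j$} is one attached to a section of $\operatorname{Ind}_{Q_j}^G(|\det|^z\otimes1)$ which is finite under the maximal compact subgroup. We use the following known facts.

\begin{enumerate}
\item[(E1)] In $\re s\ge1$, the poles of $E(g,s)$ are simple and lie at the points $\rho-m$ with $0\le m<n/2$. The residue at $\rho$ is a positive constant \cite{KR94}. If $\zeta^*$ is the completed zeta function, then
\[
\zeta^*(s+\rho)\prod_{l=1}^{n/2}\zeta^*(2s+n+1-2l)\cdot E(g,s)
\]
is even in $s$, and becomes entire of finite order after multiplication by a fixed polynomial \cite{Kal,Mul}.
\item[(E2)] (First term identity, \cite{KR94}; see also \cite[\S1]{GQT}.) For $1\le m<n/2$, the residue of $E(g,s)$ at $\rho-m$ is a linear combination of Laurent coefficients, at $z=\frac{m-1}2$, of the spherical Eisenstein series of type $m$.
\end{enumerate}

Now let $\frac n2<j\le n-2$ and $s_0=j-\rho$. Let $\mathcal R_p\subset I_n(|\cdot|_p^{s_0})$ be the space of Siegel--Weil sections of the split quadratic space of dimension $2j$. It is a submodule containing the spherical vector.

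\begin{enumerate}
\item[(E3)] (Second term identity, \cite[Theorem 1.1]{GQT}.) If $f\in\bigotimes'_p\mathcal R_p$, then $E(g,s,f)$ has at most a simple pole at $s_0$. Its residue and its constant Laurent coefficient there are linear combinations of Laurent coefficients of Eisenstein series of types $j$ and $n+1-j$.
\item[(E4)] (\cite{KR92}.) The module $I_n(|\cdot|_p^{s_0})/\mathcal R_p$ is a quotient of the Weil representation of $G(\Q_p)$ attached to a quadratic space of dimension $2n+2-2j$ and trivial discriminant.
\end{enumerate}

\section{Ikeda lifts with prescribed local data}\label{sec-ikeda}

In this section $n$ is even and $k=\kappa+\frac n2$ with an integer $\kappa\ge2$.

\subsection{The lifting}
We recall Ikeda's lifting \cite{Ike01} in the general form due to Ikeda and Yamana \cite[Theorems 1.1, 1.2 and Proposition 3.1]{IY}. Let $\tau$ be a cuspidal representation of $\mathrm{PGL}_2(\A)$ of weight $2\kappa$. Suppose that each $\tau_p$ is the irreducible submodule of a principal series $I(\mu_p,\mu_p^{-1})$, where either $\mu_p$ is unitary or $\mu_p^2=|\cdot|$. Suppose also that $\prod_p\mu_p(-1)=(-1)^\kappa$. Put $\mu'_p=\mu_p\chi_{-1,p}^{n/2}$, and let $\sigma_p$ be the unique irreducible submodule of $I_n(\mu_p')$. Then $\sigma=\bigotimes'\sigma_p$ occurs in $S_k^n$, and
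\[
a_\Phi(T)=(\det T)^{k/2}C_{\det T}\,w_T(\Phi)\qquad(\Phi\in\sigma).
\]
Here $w_T$ is the product of the normalized local Jacquet integrals. It is nonzero on $\sigma$ provided that
\begin{equation}\label{eq-St}
\chi_{\det T,p}\ne\mu_p|\cdot|^{-1/2}\quad\text{whenever }\mu_p^2=|\cdot|.
\end{equation}
The numbers $C_t$ come from the Fourier coefficients of the corresponding form of weight $\kappa+\frac12$. By Waldspurger's theorem \cite{Wal}, $C_{\det T}\ne0$ if \eqref{eq-St} holds and $L(\frac12,\tau\otimes\chi_{\det T})\ne0$. We call $\sigma$ an \emph{Ikeda lift}. A change of variables in the Jacquet integral gives
\begin{equation}\label{eq-inv}
c_\Phi(T,ha)=\prod_p\mu'_p(\det h_p)\cdot c_\Phi(T,a)\qquad(h\in\OO_T(\A_f)).
\end{equation}

\begin{lem}\label{lem-FJIkeda}
Let $2\le r<n$ be even. If $\pi\subset S_k^n$ is irreducible and $V_r(\pi)$ is not orthogonal to $V_r(\sigma)$, then $\beta(\pi)\ge r/8$.
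\end{lem}

\begin{proof}
Put $j=n-r$. The theta components of index $S$ of the forms in $\sigma$ span a quotient of the Fourier--Jacobi module $\bigotimes'_p(\sigma_p\otimes\overline{\omega_{S,p}})_{U_j(\Q_p)}$, where $\omega_S$ is the Weil representation of the Jacobi group. For almost all $p$ we have $\sigma_p=I_n(\mu'_p)$, and the local module is $I_r(\mu'_p\chi_{(-1)^{j/2}\det S,p})$. This is the computation of \cite{Ike94}: since $S$ is nondegenerate, only the open orbit of $Q_j$ on $P\backslash G$ contributes.

So every irreducible constituent of $V_r(\sigma)$ has, at almost all primes,
\[
\nu_1+\dots+\nu_r=\sum_{i=1}^r\left|\tfrac{r+1}2-i\right|=\tfrac{r^2}4.
\]
By hypothesis, $V_r(\pi)$ has an irreducible submodule isomorphic to one of them. Now apply Lemmas~\ref{lem-Up} and~\ref{lem-FJ}.
\end{proof}

\subsection{The choice of the lift}
A family of signs $\varepsilon=(\varepsilon_p)$, almost all equal to $1$, defines a character of $\OO_T(\A_f)$: its value $\varepsilon(h)$ is the product of the $\varepsilon_p$ over the primes with $\det h_p=-1$.

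\begin{prop}\label{prop-choice}
Let $T$ be positive definite, let $\prod_p\varepsilon_p=(-1)^k$, let $\mathcal S$ be a finite set of primes and let $B\ge1$. There is an Ikeda lift $\sigma\subset S_k^n$ such that:
\begin{enumerate}
\item $c_\Phi(T,1)\ne0$ for some $\Phi\in\sigma$;
\item $\mu_p'(-1)=\varepsilon_p$ for all $p$;
\item the conductor of $\mu'_p$ exceeds $p^B$ for $p\in\mathcal S$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $t=\det T$. Enlarge $\mathcal S$ so that it contains $2$, the primes at which $t$ is not a unit, and those with $\varepsilon_p=-1$. For $p\in\mathcal S$, choose a primitive Dirichlet character $\chi^{(p)}$ modulo a very high power of $p$, with $\chi^{(p)}(-1)=\varepsilon_p\chi_{-1,p}(-1)^{n/2}$. Their product $\chi$ satisfies $\chi(-1)=(-1)^\kappa$. Let $M$ be the conductor of $\chi^2$, and let $N$ be the conductor of $\xi=\overline\chi\chi_t$.

Let $q\notin\mathcal S$ be a large prime. On $S_{2\kappa}(\Gamma_0(Mq),\chi^2)$ consider the functional
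\[
\Lambda(f)=\sum_{x\bmod N}\overline{\xi(x)}\int_0^\infty f\left(\tfrac xN+iy\right)y^{\kappa-1}dy.
\]
It is a nonzero multiple of the central value of $\sum_l\xi(l)a_f(l)l^{-s}$. We apply it to the first Poincar\'e series. The identity coset contributes a nonzero constant independent of $q$. For any other coset, with bottom row $(c,d)$, we have $q\mid c$. Hence $cx/N+d$ is a nonzero element of $N^{-1}\Z$. These cosets contribute in total
\[
\ll\sum_{x\bmod N}\ \sum_{c>0,\ q\mid c}\ \sum_{(d,c)=1}c^{-\kappa}\left|\tfrac{cx}N+d\right|^{-\kappa}\ll_Nq^{-\kappa}.
\]
So $\Lambda\ne0$ for large $q$. The space is spanned by the forms $f(z)$ and $f(qz)$ with $f$ a newform, and $\Lambda(f(q\,\cdot))$ is a multiple of $\Lambda(f)$. Hence $\Lambda(f)\ne0$ for a newform $f$ of level $M$ or $Mq$.

Let $\tau$ be the representation generated by $f$, twisted by $\overline\chi$. It has trivial central character, and $L(\frac12,\tau\otimes\chi_t)\ne0$. At $p\in\mathcal S$, the level of $f$ and the conductor of its character have the same valuation. So $\tau_p$ is a unitary principal series in which $\mu_p$ agrees with $(\chi^{(p)})^{\pm1}$ on units. At $q$, it is either unramified or an unramified twist of the Steinberg representation. It is unramified elsewhere. Therefore the Ikeda lift of $\tau$ exists and satisfies (2) and (3).

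The product of the local root numbers of $\tau\otimes\chi_t$ away from $q$ is $(-1)^\kappa\prod_{p\ne q}\mu_p\chi_{t,p}(-1)=1$, since $t>0$. As the central value is nonzero, the root number at $q$ is also $1$. Thus $\tau_q\otimes\chi_{t,q}$ is not the Steinberg representation. This is \eqref{eq-St}, and (1) follows.
\end{proof}

\section{The global integral and statement of results}\label{sec-statement}

Let $n$ be even, $k\in\Z$ and $F,\Phi\in S_k^n$. For $f$ as in Section~\ref{sec-Eis}, put
\begin{equation}\label{eq-Z}
\mathcal Z(w;F,\Phi,f)=\int_Kf(y)\Big(\int_\Omega c_{yF}\,\overline{c_{y\Phi}}\,D^{-w}\Big)dy.
\end{equation}
Unfolding the Eisenstein series and integrating over the unipotent radical of $P$ gives, for $\re w>\rho$,
\begin{equation}\label{eq-unfold}
\int_{[G]}F(g)\overline{\Phi(g)}E(g,2w-\rho,f)\,dg=C(4\pi)^{-nw}\Gamma_n(k-\rho+w)\,\mathcal Z(w;F,\Phi,f).
\end{equation}
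Here $C>0$ and $\Gamma_n(z)=\prod_{l=0}^{n-1}\Gamma(z-\frac l2)$. The gamma factor comes from integrating $(\det Y)^{k-\rho+w}e^{-4\pi\tr(TY)}$ over $Y>0$ against the invariant measure.

Take $\Phi=F\ne0$ and $f=1$. All terms are then nonnegative, so
\begin{equation}\label{eq-RSupper}
\int_\Omega|c_F|^2D^{-w}<\infty\qquad(w>\rho).
\end{equation}
Moreover, the pole at $w=\rho$ shows that for some $y\in K$,
\begin{equation}\label{eq-RSlower}
\limsup_{X\to\infty}X^{-\rho}\int_{\Omega(X)}|c_{yF}|^2>0.
\end{equation}

In the next three statements, and in their proofs, we assume that
\begin{equation}\label{eq-hyp}
n\ge10^4\text{ is even},\qquad k\in\Z,\qquad \pi\subset S_k^n\text{ is irreducible},\qquad\nu(\pi)\le n/20.
\end{equation}

\begin{thm}\label{thm-genus}
For every $F\in\pi$ we have $\int_{\Omega(X)}|c_F^\natural|^2\ll X^{\rho-n/350}$ as $X\to\infty$.
\end{thm}

\begin{thm}\label{thm-ikeda}
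Suppose that $k\ge\frac n2+2$ and that $\pi$ has a nonzero genus average. There is an Ikeda lift $\sigma\subset S_k^n$ such that $V_r(\pi)$ is not orthogonal to $V_r(\sigma)$ for any even $r\ge2$ with $r+1<n/350$.
\end{thm}

\begin{prop}\label{prop-descent}
If $n'$ is even and $2\le n'\le0.39n$, then $V_{n'}(\pi)$ has a nonzero genus average.
\end{prop}

In Section~\ref{sec-nonorth} we deduce Theorem~\ref{thm-ikeda} from Theorem~\ref{thm-genus}. The latter is proved in Section~\ref{sec-meansquare}, and Proposition~\ref{prop-descent} in Section~\ref{sec-descent}.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
If $n$ is odd, use Lemma~\ref{lem-FJ} with $j=1$ to pass to degree $n-1$. Then multiply by $\vartheta^4$ or $\vartheta^5$ so as to obtain an integral weight. Let $\pi$ be an irreducible submodule of the module generated by the resulting form. Its degree $n_1\in\{n-1,n\}$ is even, and its weight is at least $\frac{n_1}2+2$. By Lemmas~\ref{lem-FJ} and~\ref{lem-theta},
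\[
\beta(\pi)\le\max(\beta(F),\tfrac14)+\tfrac54.
\]
Choose an even $n'$ with $0.38n_1\le n'\le0.39n_1$. We claim that
\begin{equation}\label{eq-claim}
\beta(\pi)\ge\tfrac{n'}{2800}-\tfrac38.
\end{equation}

We may suppose that $\beta(\pi)\le n'/1600$. Then $\nu(\pi)\le n_1/20$ by Lemma~\ref{lem-Up}. By Proposition~\ref{prop-descent}, some irreducible $\pi'\subset V_{n'}(\pi)$ has a nonzero genus average. Its weight is an integer at least $\frac{n'}2+2$. Since $\beta(\pi')\le\beta(\pi)\le n'/1600$, we also have $\nu(\pi')\le n'/20$. Let $r$ be the largest even integer with $r+1<n'/350$, so that $r\ge n'/350-3$. Theorem~\ref{thm-ikeda} and Lemma~\ref{lem-FJIkeda} give $\beta(\pi')\ge r/8$. This proves \eqref{eq-claim}.

It follows that
\[
\max(\beta(F),\tfrac14)\ge\frac{0.38(n-1)}{2800}-\frac{13}8>\frac n{10^4}\ge10
\]
for $n\ge10^5$, which proves the theorem.
\end{proof}

\section{The non-orthogonality theorem}\label{sec-nonorth}

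In this section we prove Theorem~\ref{thm-ikeda}, assuming Theorem~\ref{thm-genus}.

By \eqref{eq-rules}, we can choose $F_0\in\pi$ and $T_0$ with $c^\natural_{F_0}(T_0,1)\ne0$. The function $h\mapsto c^\natural_{F_0}(T_0,h)$ on $\OO_{T_0}(\A_f)$ factors through the determinant, which takes values in the compact group $\prod_p\{\pm1\}$. It transforms by $\det^k$ under $\OO_{T_0}(\Q)$. So there is a family of signs $\varepsilon$ with $\prod_p\varepsilon_p=(-1)^k$ and
\begin{equation}\label{eq-eps}
\int_{\OO_{T_0}(\Q)\backslash\OO_{T_0}(\A_f)}c^\natural_{F_0}(T_0,h)\varepsilon(h)\,dh\ne0.
\end{equation}
Let $\mathcal S$ be the set of primes at which $\pi$ is ramified. Choose $B$ so that, for $p\in\mathcal S$, every character of $\GL_1$ in the cuspidal support of $\pi_p$ has conductor at most $p^B$. Let $\sigma$ be given by Proposition~\ref{prop-choice} for $T_0,\varepsilon,\mathcal S,B$, and choose $\Phi_0\in\sigma$ with $c_{\Phi_0}(T_0,1)\ne0$.

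Suppose, for a contradiction, that $V_r(\pi)$ is orthogonal to $V_r(\sigma)$ for some even $r\ge2$ with $r+1<n/350$. Put
\[
j=n-r,\qquad s_0=j-\rho,\qquad w_0=\tfrac j2=\rho-\tfrac{r+1}2.
\]
Let $F\in\pi$ and $\Phi\in\sigma$. By \eqref{eq-inv}, we may replace $c_{yF}$ by $c^\natural_{yF}$ in \eqref{eq-Z}. By Theorem~\ref{thm-genus}, \eqref{eq-RSupper} and the Cauchy--Schwarz inequality, the new expression converges absolutely for $\re w>\rho-n/700$. This half-plane contains $w_0$, so we may define
\[
\mathcal Z_0(F,\Phi,f)=\int_Kf(y)\Big(\int_\Omega c^\natural_{yF}\,\overline{c_{y\Phi}}\,D^{-w_0}\Big)dy.
\]
A translate of a standard section is a finite combination of standard sections with entire coefficients. Hence \eqref{eq-unfold} and analytic continuation show that $\mathcal Z_0$ is a $G(\A_f)$-invariant form on $\pi\otimes\overline\sigma\otimes\bigotimes'_pI_n(|\cdot|_p^{s_0})$.

\begin{lem}\label{lem-van1}
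We have $\mathcal Z_0(F,\Phi,f)=0$ for $f\in\bigotimes'_p\mathcal R_p$.
\end{lem}

\begin{proof}
The function $\Xi=F\overline\Phi$ is rapidly decreasing, and it is invariant under the maximal compact subgroup at infinity. We first show that
\begin{equation}\label{eq-const}
\int_{[G_{n-i}]}\int_{[U_i]}\Xi(uhg)\,du\,dh=0\qquad(g\in G(\A),\ 1\le i\le j).
\end{equation}

Let $i=j$. Replacing $F$ and $\Phi$ by translates and using the Iwasawa decomposition at infinity, we may take $g\in\GL_j(\R)$. Let $F_{S,x}$ and $\Phi_{S,x}$ be the theta components of index $S$, formed at a common level. By Parseval's identity on the centre of $U_j$ and the orthogonality of Jacobi theta functions, the inner integral is the function
\[
\sum_SC(S,g)(\det\operatorname{Im}Z)^{k-j/2}\sum_xF_{S,x}(Z)\overline{\Phi_{S,x}(Z)}
\]
on the Siegel half-space of degree $r$, with constants $C(S,g)>0$. Termwise integration is justified by the Cauchy--Schwarz inequality and the same formula for $|F|^2$ and $|\Phi|^2$. Each term integrates to zero, by our assumption.

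Let $i<j$. Pair the rapidly decreasing function $h\mapsto\int_{[U_i]}\Xi(uhg)\,du$ with the spherical Eisenstein series of type $j-i$ on $G_{n-i}$. By unfolding and the case $i=j$, the result is zero. That series has a nonzero constant residue, so \eqref{eq-const} follows.

Unfolding once more, we see that $\Xi$ is orthogonal to all Eisenstein series of types $i\le j$, and hence to their Laurent coefficients. Since $n+1-j=r+1\le j$, (E3) shows that the left side of \eqref{eq-unfold} is holomorphic and zero at $w_0$. As $1/\Gamma_n$ is entire, the lemma follows.
\end{proof}

\begin{lem}\label{lem-local}
For every prime $p$, there is no nonzero invariant form on $\pi_p\otimes\overline{\sigma_p}\otimes\big(I_n(|\cdot|_p^{s_0})/\mathcal R_p\big)$.
\end{lem}

\begin{proof}
Suppose that there is one. By (E4) and the unitarity of $\sigma_p$, we obtain a nonzero map
\[
\pi_p\otimes C_c^\infty(V^n)\longrightarrow\sigma_p\subset I_n(\mu_p'),
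\]
where $V$ is a quadratic space of dimension $2r+2$. By Frobenius reciprocity, there is a nonzero functional on $\pi_p\otimes C_c^\infty(V^n)$ on which $P(\Q_p)$ acts by $\mu'_p(\det)|\det|^\rho$. In the Weil representation, $m(a)$ acts by $\varphi(x)\mapsto|\det a|^{r+1}\varphi(xa)$. The element $u(b)$ acts by multiplication by $\psi_p(\tr(bQ(x)))$, where $Q(x)$ is the moment matrix of $x$.

By the localization principle \cite[\S6]{BZ} and Frobenius reciprocity, there are $x\in V^n$ and a nonzero functional on $\pi_p$ which is equivariant under the stabilizer of $x$ in $P(\Q_p)$. The character is the product of $\mu'_p(\det)$, a positive character and $u(b)\mapsto\psi_p(-\tr(bQ(x)))$. Put $d=n-2r-2$. Moving $x$ in its $\GL_n$-orbit, we may assume that its first $d$ coordinates are zero. The stabilizer then contains $\GL_d\ltimes U_d$. The character is trivial on $U_d$, and on $\GL_d$ it equals $\mu'_p(\det)|\det|^c$ for some real $c$.

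So the Jacquet module of $\pi_p$ along $U_d$ has this character of $\GL_d$ as a quotient. Hence the cuspidal support of $\pi_p$ contains $d$ characters $\mu'_p|\cdot|^{c'+1},\dots,\mu_p'|\cdot|^{c'+d}$. For $p\in\mathcal S$ this contradicts the choice of $B$. For $p\notin\mathcal S$ it gives $\nu(\pi)\ge\frac{d-1}2>\frac n{20}$, contrary to \eqref{eq-hyp}.
\end{proof}

Starting from Lemma~\ref{lem-van1}, we use Lemma~\ref{lem-local} to replace $\mathcal R_p$ by $I_n(|\cdot|_p^{s_0})$, one prime at a time. Since each $\mathcal R_p$ contains the spherical vector, we find that $\mathcal Z_0=0$. Take for $f$ the characteristic function of $P(\widehat\Z)K'$, where $K'\subset K$ is an open subgroup fixing $F$ and $\Phi$. By \eqref{eq-rules}, the inner integral in $\mathcal Z_0$ is constant on this set. Therefore
\[
\int_\Omega c_F^\natural\,\overline{c_\Phi}\,D^{-w_0}=0\qquad\text{for all }F\in\pi,\ \Phi\in\sigma.
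\]

Consider the finite complex measure $c^\natural_{F_0}\overline{c_{\Phi_0}}D^{-w_0}$ on $\Omega$, and push it forward to $\Sym_n(\A_f)$ by $(T,a)\mapsto T[a]$. The last identity, applied to $u(b)F_0$ and $\Phi_0$, says that the Fourier transform of the image measure vanishes. So the image measure is zero.

Now let $\mathcal U\subset\GL_n(\widehat\Z)$ be an open subgroup such that $m(\mathcal U)$ fixes $F_0$ and $\Phi_0$. By the Hasse--Minkowski theorem, the preimage of the compact set $T_0[\mathcal U]$ consists of the classes of the pairs $(T_0,hv)$ with $h\in\OO_{T_0}(\A_f)$ and $v\in\mathcal U$. This is a nonempty open subset of $\Omega$. By \eqref{eq-inv}, our measure assigns to it a positive multiple of
\[
\overline{c_{\Phi_0}(T_0,1)}\int_{\OO_{T_0}(\Q)\backslash\OO_{T_0}(\A_f)}c^\natural_{F_0}(T_0,h)\varepsilon(h)\,dh.
\]
This is nonzero by \eqref{eq-eps}. The contradiction proves Theorem~\ref{thm-ikeda}.

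\section{The mean square estimate}\label{sec-meansquare}

We bound a genus average by an average over neighbouring lattices at a prime $p$. To save a power of $X$ which is linear in $n$, we must take $p$ as large as $X^{c/n}$. This requires a uniform estimate for an incomplete Eisenstein series.

\subsection{An incomplete Eisenstein series}
For $g\in G(\A)$, let $\hgt(g)$ be the maximum of $1$ and the numbers $\|xg\|^{-1}$, where $0\ne x\in\Q^{2n}$ and $\|\cdot\|$ is the product of the standard local norms. On a Siegel set with torus coordinates $t_1\gg\dots\gg t_n\gg1$ we have $\hgt(g)\asymp t_1$. Cusp forms are $\ll_A\hgt^{-A}$ for all $A$. Put $W(x)=e^{-(\log x)^2}$ and
\[
\mathcal E_X(g)=X^{-\rho}\sum_{\gamma\in P(\Q)\backslash G(\Q)}W(XH(\gamma g)^2).
\]

\begin{lem}\label{lem-count}
For $X\ge1$ we have $\mathcal E_X(g)\ll\hgt(g)^{2n^2}$. If $X\ge\hgt(g)^{10n}$, then $\mathcal E_X(g)\ll1$.
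\end{lem}

\begin{proof}
Take $g$ in a Siegel set. By Mellin inversion,
\[
\mathcal E_X(g)=\frac{\sqrt\pi}{2\pi i}\int_{\re w=\rho+\frac12}e^{w^2/4}X^{w-\rho}E(g,2w-\rho)\,dw.
\]
Since $H(\gamma g)\ll\hgt(g)^nH(\gamma)$, we have $E(g,s)\ll\hgt(g)^{n(n+2)}$ on $\re s=\rho+1$. By (E1), the Phragm\'en--Lindel\"of principle and Stirling's formula,
\[
E(g,s)\ll\hgt(g)^{2n^2}e^{O(|s|)}
\]
for $1\le\re s\le\rho+1$, away from the poles.

Next we bound the residue at $s=\rho-m$, where $1\le m<n/2$. By (E2), it is an automorphic form whose cuspidal support lies on the Borel subgroup. Up to logarithms, its constant term involves only the characters $t^{\varrho+v\lambda}$, where
\[
\varrho=(n,\dots,1),\qquad\lambda=(0,1,\dots,m-1,-(n-m),\dots,-1),
\]
and the Weyl element $v$ is positive on the positive roots of $\GL_m\times G_{n-m}$. Such a $v$ preserves the order and the signs of the last $n-m$ entries. The corresponding entries of $\varrho+v\lambda$ therefore lie in $[0,m]$. The other $m$ entries have absolute value at most $n+m$. So the absolute values add up to at most $2mn$, and the residue is $\ll\hgt(g)^{3mn}$ by \cite[Lemma I.4.1]{MW}.

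Moving the contour to $\re s=1$, we get
\[
\mathcal E_X(g)\ll\sum_{0\le m<n/2}X^{-m/2}\hgt(g)^{3mn}+X^{-(n-1)/4}\hgt(g)^{2n^2}.
\]
Both assertions follow.
\end{proof}

The computation which gives \eqref{eq-unfold} also gives
\[
X^\rho\int_{[G]}|F|^2\mathcal E_X=\int_K\int_\Omega|c_{yF}|^2\,\widetilde W(X/D)\,dy,
\]
where $\widetilde W$ is a positive continuous function depending only on $n$ and $k$. So if $F$ is fixed by an open subgroup $K'\subset K$, then
\begin{equation}\label{eq-ms}
\operatorname{vol}(P(\widehat\Z)K')\int_{\Omega(X)}|c_F|^2\ll_{n,k}X^\rho\int_{[G]}|F|^2\mathcal E_X.
\end{equation}

\subsection{Neighbouring lattices}
Fix $F\in\pi$ and put $\nu=n/20$. Let $X$ be large, put $Y=X^{1/(50n)}$, and let $p\in[Y,2Y]$ be prime. Then $F$ is fixed by $K_p=G(\Z_p)$. Let $\Omega_p(X)\subset\Omega(X)$ be the set on which $T[a]_p\in\GL_n(\Z_p)$, that is, on which the lattice $L_p$ is unimodular. A point of $\Omega(X)$ in the support of $c_F$ or $c_F^\natural$ lies in $\Omega_p(X)$ unless $p$ divides the numerator of $D$. This numerator is $\ll X$. Hence
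\begin{equation}\label{eq-cover}
\text{the sets }\Omega_p(X)\text{ for any }51n\text{ primes in }[Y,2Y]\text{ cover these supports in }\Omega(X).
\end{equation}

For $1\le i\le n/2$, put $t_i=\operatorname{diag}(p1_i,1_{n-2i},p^{-1}1_i)$. Let $\mathcal A_i$ be a set of representatives for $\GL_n(\Z_p)t_i\GL_n(\Z_p)/\GL_n(\Z_p)$. On $\Omega_p(X)$ define
\[
N_ic_F(T,a)=\sum_{t\in\mathcal A_i}c_F(T,at).
\]
Only the $t$ for which $T[at]_p$ is integral, and hence unimodular, contribute. By the Cartan decomposition of $\OO_T(\Q_p)$, the operator $N_i$ acts on the function $h\mapsto c_F(T,ha)$ as the Hecke operator of $\OO_T(\Q_p)$ attached to the cocharacter $(1^i,0,\dots,0)$. (It is zero if $i$ exceeds the Witt index, which is $\frac n2$ or $\frac n2-1$.) Its degree is $\asymp p^{i(n-i-1)}$.

\begin{prop}\label{prop-neighbour}
We have $\int_{\Omega_p(X)}|N_ic_F|^2\ll X^\rho\,p^{i(n-i-1+4\nu)}$.
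\end{prop}

\begin{proof}
Put
\[
F_i=\sum_{t\in\mathcal A_i}\int_{\Sym_n(\Z_p)}u(b)m(t)F\,db.
\]
By \eqref{eq-rules}, $c_{F_i}=N_ic_F$ on $\Omega_p(X)$.

We first bound the Petersson norm of $F_i$. We have $\#\mathcal A_i\asymp p^{2i(n-i)}$. For $t\in\mathcal A_i$, the index of $\Sym_n(\Z_p)\cap t\Sym_n(\Z_p)\,{}^tt$ in $\Sym_n(\Z_p)$ is $\iota=p^{i(n-i+1)}$. So
\[
F_i=\iota^{-1}\sum_{g\in\mathcal B}gF,
\]
where $\mathcal B$ consists of $\iota\,\#\mathcal A_i$ distinct elements of $\mathcal C=K_pm(t_i)K_p/K_p$. The spherical function of $\pi_p$ is bounded in absolute value by the positive spherical function $\omega$ with parameters $p^{\nu_1},\dots,p^{\nu_n}$. For $g\in\mathcal C$, the product formula for $\omega$ and \eqref{eq-Mac} give
\[
\sum_{g'\in\mathcal C}\omega(g^{-1}g')=\#\mathcal C\cdot\omega(m(t_i))^2\ll p^{4i\nu}.
\]
Consequently
\begin{equation}\label{eq-norm}
\|F_i\|^2\ll\iota^{-2}\,\#\mathcal B\;p^{4i\nu}\ll p^{i(n-i-1+4\nu)}.
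\end{equation}

The form $F_i$ is fixed by $P(\Z_p)$ and by the principal congruence subgroup of level $p^2$. So $F'=m(p1_n)F_i$ is fixed by the elements of $K_p$ whose upper right block is divisible by $p^2$. The product of $P(\Z_p)$ and this group is the big cell of $K_p$, which has volume $\gg1$. Put $X'=Xp^{-2n}$. By \eqref{eq-rules} and \eqref{eq-ms},
\[
\int_{\Omega(X)}|c_{F_i}|^2=p^{2n\rho}\int_{\Omega(X')}|c_{F'}|^2\ll X^\rho\int_{[G]}|F'|^2\mathcal E_{X'}.
\]

We have $X'\ge Y^{40n}$. By Lemma~\ref{lem-count}, the region $\hgt(g)\le Y^4$ contributes $\ll\|F_i\|^2$ to the last integral. Now let $\hgt(g)>Y^4$. The value $F'(g)$ is a combination, of total weight $\#\mathcal A_i\ll\hgt(g)^{n^2}$, of values $F(gy)$ with $y\in G(\Q_p)$ and $p^2y^{\pm1}$ integral. For such $y$,
\[
\hgt(gy)\ge p^{-2}\hgt(g)\gg\hgt(g)^{1/2}.
\]
By the rapid decay of $F$ and Lemma~\ref{lem-count}, this region contributes $O(1)$. The proposition now follows from \eqref{eq-norm}.
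\end{proof}

\subsection{Proof of Theorem~\ref{thm-genus}}
Take $i=\frac n2-1$. The group $\SO_T(\Q_p)$ acts transitively on unimodular lattices. So on $\Omega_p(X)$, the genus average of $N_ic_F$ is $c_F^\natural$ times the degree of $N_i$. Averaging over $\SO_T$ does not increase the $L^2$-norm on $\Omega_p(X)$. Proposition~\ref{prop-neighbour} therefore gives
\[
\int_{\Omega_p(X)}|c^\natural_F|^2\ll X^\rho p^{-i(n-i-1-4\nu)}=X^\rho p^{-(\frac n2-1)\frac{3n}{10}}\le X^\rho p^{-n^2/7}\le X^{\rho-n/350}.
\]
Summing over $51n$ primes and using \eqref{eq-cover} proves the theorem.

\section{Non-vanishing of genus averages}\label{sec-descent}

It remains to prove Proposition~\ref{prop-descent}. Put $j=n-n'\ge0.61n$, and let $b$ be the integer with $\frac n{10}+1\le b<\frac n{10}+2$. For $F\in\pi$, the function $h\mapsto c_F(T,ha)$ extends to an automorphic form on $\OO_T(\A)$ on which $\OO_T(\R)$ acts by $\det^k$. By \eqref{eq-rules}, for fixed $T$ these forms make up an $\OO_T(\A)$-module $\mathcal W_T$. It is semisimple, since $[\OO_T]$ is compact.

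\begin{lem}\label{lem-oneprime}
There are $T$, an irreducible $\eta\subset\mathcal W_T$ and an odd prime $p$ such that $\eta_p$ is spherical with respect to a unimodular lattice and has all its exponents at most $b$.
\end{lem}

\begin{proof}
By \eqref{eq-RSlower} and \eqref{eq-cover}, there are $F\in\pi$, arbitrarily large $X$ and primes $p\in[Y,2Y]$ with $\int_{\Omega_p(X)}|c_F|^2\gg X^\rho$. For these, Proposition~\ref{prop-neighbour} gives
\[
\sum_{i=1}^{n/2}p^{-i(n-i-1+4\nu)}\int_{\Omega_p(X)}|N_ic_F|^2\le C\int_{\Omega_p(X)}|c_F|^2,
\]
with $\nu=n/20$ and $C$ independent of $p$. The same inequality must then hold for the integrals over $[\OO_T]$ of one nonzero function $h\mapsto c_F(T,ha)$. Decomposing this function orthogonally, we find an irreducible $\eta\subset\mathcal W_T$, spherical at $p$, on which each $N_i$ has eigenvalue $\ll p^{i(n-i-1)/2+2i\nu}$.

Let $\alpha_l$ be the parameters of $\eta_p$ on a maximal split torus. The orbit sum attached to $(1^i,0,\dots,0)$ is the $i$-th elementary symmetric function of the numbers $\alpha_l+\alpha_l^{-1}$. By \eqref{eq-Mac} and induction on $i$, it is $\ll p^{2i\nu}$. Hence $\alpha_l^{\pm1}\ll p^{2\nu}=p^{n/10}$. It suffices to take $p$ large.
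\end{proof}

Fix $T$, $\eta$ and $p$ as in the lemma. A \emph{sign character} of $\OO_T(\A)$ is a product of the local determinant characters over a finite set of places of even cardinality. It is automorphic.

\begin{lem}\label{lem-lift}
Some twist of $\eta$ by a sign character has a nonzero global theta lift to $G_{j'}$ for some $j'\le j$.
\end{lem}

\begin{proof}
Suppose not. We first bound the exponents of $\eta$ at almost all primes. By \cite{Ral84}, the first nonzero lift of $\eta$ is cuspidal and occurs on $G_{j_0}$ with $j_0\le n$. By assumption $j_0>j$. Let $\Theta$ be an irreducible constituent of this lift. At $q=p$ and at almost all primes $q$, the representation $\Theta_q$ is unramified. Its multiset $\mathsf E_q$ of exponents consists of those of $\eta_q$ together with the integers $l$ with $|l|\le j_0-\frac n2$; see \cite{Ral82,MVW}.

By \cite[Theorem 0.1 and \S2]{CFK}, there is an automorphic representation of $\GL_{2j_0+1}(\A)$ with the same Satake parameters as $\Theta$ at all these primes, including $p$. It is a constituent of a representation induced from twists $\tau_i|\det|^{x_i}$, with $\tau_i$ unitary cuspidal and $x_i$ real. The exponents of each $\tau_{i,q}$ lie in $(-\frac12,\frac12)$ by \cite{JS}. So there is a bijection from $\mathsf E_q$ to $\mathsf E_p$ which moves each element by less than $1$. It carries the elements $\ge b+1$ to elements $>b$. The multiset $\mathsf E_p$ has exactly $j_0-\frac n2-b$ elements $>b$. The integers $l$ already supply that many elements $\ge b+1$ of $\mathsf E_q$. Hence, for almost all $q$, the exponents of $\eta_q$ are less than $b+1$.

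We now choose the sign character. At a finite prime $q$, the first occurrence indices of $\eta_q$ and $\eta_q\otimes\det$ in the tower $(G_i)$ add up to $n$, by the conservation relation \cite{SZ}. So one of them is at most $\frac n2\le j$. Suppose in addition that $\eta_q$ is unramified with exponents less than $b+1$. If one of the two twists occurs at an index $i\le\frac n2-2$, then Kudla's theorem on cuspidal supports \cite{Kud} shows that $\frac n2-i-1$ is an exponent. Thus both indices are at least $\frac n2-b-1$, and so both are at most $\frac n2+b+1\le j$. This applies at $p$ and at almost all $q$.

We may therefore choose a sign character $\varepsilon$ such that $\eta\otimes\varepsilon$ is trivial at infinity and has a nonzero local lift to $G_j$ at every place. The sign at $p$ is used to meet the parity condition.

Since $j-\frac n2+1>b+2$, the partial standard $L$-function of $\eta\otimes\varepsilon$ converges absolutely at $s=j-\frac n2+1$. The remaining local factors have no zeros. Also $n-1<2j\le2(n-1)$, and the lifts of $\eta\otimes\varepsilon$ to $G_i$ vanish for $i<j$. In this situation \cite[Theorems 1.2(ii) and 1.3(ii)]{GQT} assert that the global lift to $G_j$ is nonzero, provided that all local lifts are nonzero and the complete $L$-function does not vanish at $j-\frac n2+1$. Both conditions hold, so we have a contradiction.
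\end{proof}

Split the theta kernel in Lemma~\ref{lem-lift} into $\OO_T(\Q)$-orbits of $j'$-tuples of vectors. We find a form in $\eta\otimes\varepsilon$ with nonzero integral over $[\OO(V)]$, where $V\subset\Q^n$ is the orthogonal complement of $j'$ vectors. Thus $\dim V\ge n'$. The restrictions of the forms in $\eta\otimes\varepsilon$ to $[\OO(V)]$ make up a semisimple module, which therefore contains the constant functions.

Choose a subspace $V'\subset V$ of dimension $n'$. Since $\varepsilon$ is trivial on $\SO_T(\A)$, some form in $\mathcal W_T$ has nonzero integral over $[\SO(V')]$. After a rational change of basis, we may assume that $T=S\oplus T_1$, where $T_1$ is the form on $V'$. So there is $F\in\pi$ with
\[
\int_{\SO_{T_1}(\Q)\backslash\SO_{T_1}(\A_f)}c_F(S\oplus T_1,1_j\oplus h)\,dh\ne0.
\]
By \eqref{eq-SL}, this says that $c^\natural_{R_SF}(T_1,1)\ne0$. This proves Proposition~\ref{prop-descent}, and the proof of Theorem~\ref{thm-main} is complete.

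\end{document}
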